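\documentclass{amsart}
\usepackage{a4wide,amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\soc}{\operatorname{soc}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathbf i}
\newcommand{\rr}{\mathbf r}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\uu}{\mathfrak u}
\newcommand{\mm}{\mathbf m}
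\newcommand{\nn}{\mathbf n}
\newcommand{\Cat}{\mathcal C}
\newcommand{\Hk}{\mathcal H}
\newcommand{\FF}{\mathfrak F}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}

\begin{document}

\title[Representations of arbitrary covers of $\GL_r(D)$]
{Classification of irreducible and unitary representations of arbitrary covers
of the general linear group and its inner forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a central division algebra over a non-archimedean local field $F$.
We classify the irreducible genuine representations of every finite central covering
of $\GL_r(D)$ in terms of cuspidal data, and we determine which of them are unitarizable.
The first result extends a theorem of Kaplan, Lapid and Zou on the Kazhdan--Patterson
coverings of $\GL_r(F)$. We also express the cuspidal reducibility points in terms of
Whittaker models.
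\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be a non-archimedean local field. Two theorems describe the smooth complex
representations of $\GL_r(F)$ once the cuspidal ones are granted.
Zelevinsky parametrized the irreducible representations by multisegments \cite{Ze},
and Tadi\'c found the multisegments that give unitarizable representations \cite{Ta}.
Both theorems are known for the inner forms $\GL_r(D)$ as well.
A uniform treatment, with the history, is in \cite{LM16}.

Kaplan, Lapid and Zou proved the first theorem for the coverings of $\GL_r(F)$ introduced
by Kazhdan and Patterson \cite{KP}, and remarked that it also holds for the covering now
named after Savin \cite[Theorem 7.5]{KLZ}.
Their segments are built from a reducibility point $s_\rho$, which they left undetermined.
Zou computed it for Kazhdan--Patterson coverings in characteristic $0$ through the
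metaplectic correspondence \cite{Zo1}, and for both families in the tame case through
types \cite{Zo2}. Gao, Wang and Zou found the wavefront sets for the same two families
in the tame case \cite{GWZ}. They point out that Zelevinsky's construction cannot suffice
for a general Brylinski--Deligne covering, where induction from a unitary cuspidal
representation may be reducible. When the blocks of the Levi subgroups commute,
Heiermann and Wu describe the Bernstein components by extended affine Hecke algebras \cite{HW}.
We know of no classification for general coverings, and of no description of the unitary
dual of the Kazhdan--Patterson coverings in general rank.

Here we treat an \emph{arbitrary} topological central extension $G$ of $\GL_r(D)$ by a
finite cyclic group. Nothing is assumed about the characteristic of $F$ or the degree of
the covering, and $G$ need not come from the construction of \cite{BD}.
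The results are as follows.
\begin{enumerate}
\item The irreducible genuine representations of $G$ are parametrized by pairs $(\mm,\xi)$.
Here $\mm$ is a multisegment, with one of at most two markings, taken modulo an explicit
finite group $X$ of characters, and $\xi$ amounts to an irreducible projective representation
of the stabilizer of $\mm$ in $X$. The cocycle depends only on the cuspidal support.
Each representation is the socle of a standard module and occurs in it once
(Theorem \ref{thm: main}).
\item The representation attached to $(\mm,\xi)$ is unitarizable if and only if $\mm$ has the
shape prescribed by Tadi\'c (Theorem \ref{thm: unitary}).
\item For Kazhdan--Patterson coverings, and for all coverings with commuting blocks, the
composition multiplicities of standard modules are those of the linear case
(Theorem \ref{thm: reduced} and Corollary \ref{cor: KP}).
\item The number $1/s_\rho$ is an integer. It is the largest length of a segment $\Delta$
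on $\rho$ for which $Z(\Delta)$ is generic (Theorem \ref{thm: srho}).
\end{enumerate}

The first difficulty is that the blocks of a Levi subgroup do not commute. The metaplectic
tensor product of \cite{KLZ} depends on features of the Kazhdan--Patterson cocycle, so we
change the group instead. After multiplying the group law by a cocycle pulled back from
$F^\times$, we obtain a covering $G^\flat$ whose blocks commute up to the sign rule of
superalgebra. One returns from $G^\flat$ to $G$ by tensoring with a Heisenberg representation
(\S\ref{sec: clifford}). The parameter $\xi$ arises at this step, much as in the passage from
$\GL_r$ to $\SL_r$ \cite{GK}. The remaining signs are handled as in Schur's theory of spin
representations; compare \cite{Ka}.

The second difficulty is to show that $G^\flat$ has no $R$-groups. This amounts to the existence
of a pole of an intertwining operator (\S\ref{sec: corank}). We use the integral of Olshanski
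\cite{Ol}, in the form given in \cite[\S6]{KLZ}, but replace its evaluation by a positivity
argument. Following the method of Heiermann \cite{He} and Solleveld \cite{So}, we then identify
categories of representations of $G^\flat$ with categories of modules over graded Hecke algebras
of type $A$ (\S\ref{sec: hecke}), and Zelevinsky's theorem can be transported.
It is not formal that these equivalences preserve unitarizability. We prove it by adapting
arguments of Tadi\'c, Badulescu and Lapid--M\'{\i}nguez \cite{Ta,Ba,LM16}.
The value of $s_\rho$ then follows from Bernstein's idea of restricting a unitary
representation to the mirabolic subgroup \cite{Be}.

As in \cite{KLZ}, the cuspidal representations themselves are not classified.

\section{Notation and preliminaries}

Let $D$ be a central division algebra of dimension $d^2$ over $F$, with maximal order
$\mathfrak o$, and let $\varpi$ be a uniformizer of $F$. The reduced norm $\Nrd$ identifies the
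abelianization of $\GL_r(D)$ with $F^\times$, and we use it to pull back functions on $F^\times$.
Put $\nu=\abs{\Nrd}^d$. For a block diagonal matrix, $\nu_i$ denotes $\nu$ of the $i$-th block.

Fix a finite subgroup $\mu$ of $\C^\times$. A \emph{covering} of $\GL_r(D)$ is a topological
central extension $G_r$ of it by $\mu$. Parabolic subgroups of $G_r$, Levi subgroups and their
blocks are defined as inverse images, and $K$ is the inverse image of $\GL_r(\mathfrak o)$.
Levi subgroups are always standard. Unipotent radicals are lifted by their canonical splittings,
which respect conjugation \cite[Appendix I]{MW}. For a Levi subgroup $M$ we denote by $z_i$ a lift
of the scalar $\varpi^{\abs\mu}$ of its $i$-th block. The $z_i$ generate a cocompact subgroup of
the center of $M$.

Representations are smooth and genuine, that is, $\mu$ acts through its inclusion in $\C^\times$.
(Contragredients and complex conjugates are genuine for the inverse inclusion.)
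We write $\ii$ and $\rr$ for normalized parabolic induction and Jacquet functors along block upper
triangular subgroups, $\soc$ and $\cos$ for socle and cosocle, and $\tau^w(m)=\tau(wmw^{-1})$.
The socle, the cosocle and the unitarizability of a representation of finite length are unchanged
by restriction to an open normal subgroup of finite index.

We use freely the following results, which hold for coverings as in the linear case
\cite{BZ,BJ,KS,Li}: admissibility of irreducible representations; projectivity of cuspidal
representations for a fixed central character; the geometric lemma and the theory of cuspidal
support; Frobenius reciprocity and, for admissible representations, the second adjunction;
Casselman's criterion for square-integrability; and the rationality and multiplicativity of the
standard intertwining operators \cite[\S2.4]{Li}. In particular, if the representations induced
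from $\tau$ along two opposite maximal parabolic subgroups are irreducible, then they are
isomorphic, by the leading Laurent coefficient of the intertwining operator.

\subsection{Towers}

A \emph{tower} is a sequence of coverings $G_1\subset G_2\subset\cdots$ lying over the upper left
corner embeddings. Several arguments below pass to a group of larger rank, so we need the
following lemma. (For $r=1$ all representations are cuspidal and there is nothing to classify.)

\begin{lemma}
Every covering $G_r$ with $r\ge2$ belongs to a tower.
\end{lemma}

\begin{proof}
Let $\mu(F)$ be the group of roots of unity of $F$. Deligne attached to every absolutely almost
simple, simply connected $F$-group a topological central extension of its $F$-points by $\mu(F)$,
functorially for homomorphisms of Dynkin index one \cite{De}; see also \cite{BD}.
For isotropic groups it is the universal topological central extension \cite{Pr}.
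Thus the inverse image $S_r\subset G_r$ of $\SL_r(D)$ is its pushout along a homomorphism
$\mu(F)\to\mu$. The same pushout for $\SL_R(D)$, $R\ge r$, gives groups
$S_r\subset S_{r+1}\subset\cdots$.

Conjugation by $g\in\GL_R(D)$ lifts to an automorphism of $S_R$ that is trivial on $\mu$.
The lift is unique because $\SL_R(D)$ is perfect. Hence we get an action, and for $g\in\GL_r(D)$
it extends the conjugation action of $G_r$ on $S_r$. It is separately continuous, since $S_R$ is
generated by $\mu$ and commutators, and so it is continuous by Ellis's theorem.
The elements $(s^{-1},s)$, $s\in S_r$, form a closed normal subgroup of $S_R\rtimes G_r$.
The quotient $G_R$ maps onto $\SL_R(D)\GL_r(D)=\GL_R(D)$ with central kernel $\mu$, and these
groups are nested. For $R<r$ take inverse images in $G_r$.
\end{proof}

From now on we work with a tower.

\subsection{Unitarizability}

Suppose that the Levi subgroup $H$ is obtained from $M$ by merging the blocks $i$ and $i+1$,
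and that both have size $a$. Let $u_\pm(x)$, $x\in\Mat_a(D)$, be the corresponding upper and
lower unipotent elements of $H$. For a representation $\tau$ of $M$ put
\begin{equation}\label{eq: w}
w=u_+(-1)u_-(1)u_+(-1),\qquad \tau_t=\tau\cdot(\nu_i/\nu_{i+1})^{t/2}.
\end{equation}
The element $w$ exchanges the two blocks. We recall three standard arguments.

\begin{lemma}\label{lem: unit}\
\begin{enumerate}
\item\label{u1} Parabolic induction preserves unitarizability. If $\tau$ is irreducible and
Hermitian and $\ii(\tau)$ is irreducible and unitarizable, then $\tau$ is unitarizable.
\item\label{u2} In the setting of \eqref{eq: w}, let $\tau\simeq\tau^w$ be irreducible and
unitarizable, and let $t_0>0$. If $\ii(\tau_t)$ is irreducible for $0\le t<t_0$, then all
irreducible subquotients of $\ii(\tau_t)$, $0\le t\le t_0$, are unitarizable.
\item\label{u3} Let $\pi$ be a unitarizable representation of a group containing an $F$-vector
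space $V$ and an element $z$ that acts on $V$ by a scalar of absolute value less than $1$.
Then every eigenvalue $\lambda$ of $z$ on the coinvariants $\pi_V$ satisfies $\abs\lambda\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{u1} An invariant Hermitian form on $\tau$ induces one on $\ii(\tau)$. Functions of small
support show that either form is definite only if the other is. On an irreducible representation
the invariant form is unique up to a scalar.

\eqref{u2} The intertwining operator gives a nonzero meromorphic family of invariant sesquilinear
forms on $\ii(\tau_t)$, realized on a fixed space of functions on $K$. Take the Hermitian part of a
suitable multiple, and clear zeros and poles. We get an analytic family of nonzero invariant
Hermitian forms on $[0,t_0]$. They are nondegenerate for $t<t_0$ and definite at $0$, hence
definite for $t<t_0$ by admissibility. The forms on the graded pieces of the Jantzen filtration at
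$t_0$ are then definite too.

\eqref{u3} Fix a lattice $V_0\subset V$ and let $e_n$ be the orthogonal projection onto the vectors
fixed by $z^{-n}V_0z^n$. Let $v$ lift an eigenvector. For large $n$ we have $e_nv\ne0$ and
$ze_{n+1}v=e_nzv=\lambda e_nv$, while $\|e_{n+1}v\|\le\|e_nv\|$.
\end{proof}

\section{Clifford theory}\label{sec: clifford}

\subsection{Reduced towers}

Let $x$ and $y$ lie in two different blocks of a Levi subgroup. The commutator $[x,y]\in\mu$ is
bimultiplicative, so it depends only on the reduced norms. To compute it we may take $x$ and $y$
over diagonal matrices with a single entry different from $1$, and conjugation by permutation
matrices shows that the positions of these entries do not matter. Therefore
\[
[x,y]=\beta(\Nrd x,\Nrd y)
\]
for a single bicharacter $\beta$ of $F^\times$, and $\beta(a,b)\beta(b,a)=1$.
Since $\beta$ is locally constant and $F^\times/\varpi^{\abs\mu\Z}$ is compact, $\beta$ factors
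through a finite quotient. The function $\eps(a)=\beta(a,a)$ is a character with $\eps^2=1$.
Write $\eps(a)=(-1)^{p(a)}$, and call an element even or odd according to the value of $p$.

\begin{definition}
The tower is \emph{reduced} if $\beta(a,b)=(-1)^{p(a)p(b)}$.
\end{definition}

In general $\beta_0(a,b)=(-1)^{p(a)p(b)}\beta(a,b)$ is alternating. Let $A$ be the quotient of
$F^\times$ by the radical of $\beta_0$, and let $X$ be the character group of $A$.
Write $A$ as a product of cyclic groups with generators $a_i$. Define a bicharacter $c$ of $A$ by
$c(a_i,a_j)=\beta_0(a_i,a_j)$ for $i<j$ and $c(a_i,a_j)=1$ otherwise, so that
$c(a,b)/c(b,a)=\beta_0(a,b)$. Let $G_r^\flat$ be the space $G_r$ with the multiplication
\[
g*h=c(\Nrd g,\Nrd h)^{-1}gh .
\]
The groups $G_r^\flat$ form a reduced tower.

As $\beta_0$ is nondegenerate on $A$, the twisted group algebra $\C[A,c]$ is a matrix algebra.
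Let $\eta$ be its simple module, so that $\eta(a)\eta(b)=c(a,b)\eta(ab)$. Reindexing the basis
$\eta(a)$, we get
\[
\End_\C(\eta)=\bigoplus_{\chi\in X}\C R_\chi,\qquad R_\chi\eta(a)=\chi(a)^{-1}\eta(a)R_\chi .
\]
If $M$ is a Levi subgroup and $\pi$ is a representation of $M^\flat$, then $\pi\otimes\eta$ is a
representation of $M$. For irreducible $\pi$ let $X_\pi=\{\chi\in X\mid\pi\chi\simeq\pi\}$, and
choose isomorphisms $\theta_\chi:\pi\to\pi\chi$ for $\chi\in X_\pi$.

\begin{proposition}\label{prop: eta}
The exact functor $\pi\mapsto\pi\otimes\eta$ commutes with parabolic induction and, in finite
length, with socles and cosocles. For $\pi\in\Irr M^\flat$ the representation $\pi\otimes\eta$ is
semisimple, and
\[
\End_M(\pi\otimes\eta)=\bigoplus_{\chi\in X_\pi}\C\,\theta_\chi\otimes R_\chi .
\]
Its constituents are $X$-twists of one another, and they are unitarizable if and only if $\pi$ is.
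Every irreducible representation of $M$ occurs in $\pi\otimes\eta$ for exactly one $X$-orbit of
$\pi\in\Irr M^\flat$.
\end{proposition}

\begin{proof}
The isomorphism $\ii(\pi)\otimes\eta\to\ii(\pi\otimes\eta)$ sends $f\otimes e$ to
$g\mapsto f(g)\otimes\eta(g)e$. The two group laws agree on the kernel of $M\to A$, and there
$\pi\otimes\eta$ is a multiple of $\pi$. This gives the claims on socles, cosocles, semisimplicity
and unitarizability.

An operator $\sum_\chi\vartheta_\chi\otimes R_\chi$ intertwines $\pi\otimes\eta$ with
$\pi'\otimes\eta$ if and only if each $\vartheta_\chi$ intertwines $\pi$ with $\pi'\chi$.
This gives the endomorphism algebra, and shows that $\pi\otimes\eta$ and $\pi'\otimes\eta$ are
isomorphic if $\pi'\in\pi X$ and disjoint otherwise.
Finally, $\Pi\in\Irr M$ occurs in $\pi\otimes\eta$ if and only if $\pi$ embeds in the finite length
representation $\Pi\otimes\eta^\vee$ of $M^\flat$. So such a $\pi$ exists, and
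$\pi\otimes\eta$ embeds in $\Pi\otimes\eta^\vee\otimes\eta=\bigoplus_{\chi\in X}\Pi\chi$.
\end{proof}

Let $b_\pi(\chi,\chi')\in\C^\times$ be the commutator of $\theta_\chi\otimes R_\chi$ and
$\theta_{\chi'}\otimes R_{\chi'}$. This alternating bicharacter of $X_\pi$ determines the twisted
group algebra $\End_M(\pi\otimes\eta)$. By inducing the operators $\theta_\chi$ we see that
\begin{equation}\label{eq: b}
X_\tau\subset X_\pi\ \text{ and }\ b_\tau=b_\pi|_{X_\tau}
\quad\text{if $\pi$ is irreducible and equals $\soc\ii(\tau)$ or $\cos\ii(\tau)$.}
\end{equation}

\subsection{Levi subgroups}

\emph{From here until \S\ref{sec: general} the tower is reduced.}
A \emph{class} is a subset $\{\pi,\pi\eps\}$ of $\Irr G_r$. It is \emph{double} if it has two
elements. We denote a class by any of its members.

A block of size $a$ in a Levi subgroup of $G_r$ is conjugate to $G_a$ by an element that moves the
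other blocks into the lower right corner. Two such elements differ by an element of the Levi
subgroup of type $(a,r-a)$, and conjugation by the latter fixes every class of $G_a$.
So the classes of any block are canonically those of $G_a$, compatibly with permutations of blocks.

\begin{lemma}\label{lem: classes}
Let $M$ be a Levi subgroup with blocks $M_1,\dots,M_k$. For $\tau\in\Irr M$, the restriction of
$\tau$ to $M_i$ is semisimple and its constituents lie in one class $\pi_i$.
Every tuple $(\pi_1,\dots,\pi_k)$ arises from exactly one set $\{\tau,\tau\eps\}$.
We have $\tau\not\simeq\tau\eps$ if and only if the number $e$ of indices $i$ with $\pi_i$ double
is odd. Finally, $\tau$ is unitarizable if and only if all the $\pi_i$ are.
\end{lemma}

We call $\pi_1,\dots,\pi_k$ the \emph{classes of $\tau$}.

\begin{proof}
If $\eps=1$ the blocks commute and the lemma is clear, so let $\eps\ne1$.
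The even part $M_i^0$ of $M_i$ commutes with the other blocks. Hence the irreducible
representations of $M^0=\prod M_i^0$ are tensor products, and their $M$-orbits correspond to tuples
of classes. Since $M/M^0\simeq(\Z/2)^k$, Clifford theory gives the first and last assertions.
It also shows that each tuple arises from a single orbit under twisting by the characters
$\eps_i$, where $\eps_i$ is $\eps$ of the $i$-th block.

If $\pi_i$ is not double, then $\tau|_{M_i^0}$ has two isotypic components. The odd elements of
$M_i$ exchange them and the other blocks preserve them. The operator $\kappa_i$ equal to $1$ on one
and $-1$ on the other is an isomorphism $\tau\to\tau\eps_i$.
If $\pi_i$ is double, let $\kappa_i$ be $1$ and $-1$ on the $\pi_i$- and $\pi_i\eps$-isotypic
components of $\tau|_{M_i}$. The odd elements of the other blocks exchange these, so $\kappa_i$ is
an isomorphism $\tau\to\tau\eps\eps_i$. Thus the orbit is $\{\tau,\tau\eps\}$.

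The product $\kappa_1\cdots\kappa_k$ maps $\tau$ to $\tau\eps^{e+1}$. This settles the case of even
$e$. For odd $e$ the product is a scalar. An isomorphism $\tau\to\tau\eps$ would anticommute with
$\kappa_i$ when $\pi_i$ is double and commute with it otherwise. It would therefore anticommute with
a nonzero scalar, which is impossible.
\end{proof}

\begin{lemma}\label{lem: frob}
Let $M\subset H$ be Levi subgroups, let $\tau_0\in\Irr M$, and let $\tau\in\Irr H$ embed in
$\ii(\tau_0)$. For each block $H_i$, some member of the $i$-th class of $\tau$ embeds in
$\ii(\tau_{0,i})$, where $\tau_{0,i}\in\Irr(M\cap H_i)$ has the classes of $\tau_0$ that belong to
$H_i$.
\end{lemma}

\begin{proof}
Evaluation at $1$ is a nonzero map $\tau\to\tau_0$. Both $\tau|_{H_i}$ and $\tau_0|_{M\cap H_i}$
are semisimple, so it has a nonzero component between two irreducible summands.
Apply Frobenius reciprocity in $H_i$.
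\end{proof}

\section{Intertwining operators in corank one}\label{sec: corank}

Let $\sigma$ be an irreducible unitary cuspidal representation of $M$, with classes
$\rho_1,\dots,\rho_k$. Let $H$ be obtained from $M$ by merging the blocks $i$ and $i+1$.
In the next proposition the essential points are the isomorphism $\sigma^w\simeq\sigma$ and the
pole. The rest has analogues for all covering groups (see \cite{FS} and \cite[\S2]{HW}), but we
include short proofs.

\begin{proposition}\label{prop: corank}\
\begin{enumerate}
\item\label{c1} If $\rho_i\ne\rho_{i+1}$ and $\chi$ is a positive character of $M$, then the
representations of $H$ induced from $\sigma\chi$ along the two parabolic subgroups with Levi
factor $M$ are irreducible and isomorphic.
\item\label{c2} If $\rho_i=\rho_{i+1}=\rho$, then $\sigma^w\simeq\sigma$. Put
$I(t)=\ii(\sigma_t)$, and use such an isomorphism to view the intertwining operator as a map
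$J(t):I(t)\to I(-t)$. Then the only real pole of $J$ is $t=0$. It is simple, and the residue is a
nonzero scalar. Moreover, $J(-t)J(t)$ is an even scalar function $j(t)$, which up to a constant
depends only on $\rho$. It has exactly two real zeros $\pm s_\rho$, $s_\rho>0$. They are simple, and
they are the real points where $I(t)$ is reducible.
\end{enumerate}
\end{proposition}

\begin{proof}
\eqref{c1} We may assume that $\chi$ is trivial on the center of $H$. By the geometric lemma,
$\sigma\chi$ occurs once in each of the two Jacquet modules with respect to $M$ of the induced
representation. Every irreducible subquotient has $\sigma\chi$ in at least one of them. So in case
of reducibility there are two constituents, and each has $\sigma\chi$ in just one Jacquet module.
If $\chi=1$, both are subrepresentations, contrary to Frobenius reciprocity. If $\chi\ne1$, one of
them is square-integrable by Casselman's criterion, hence Hermitian. Then $\sigma\chi^{-1}$ is
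$H$-conjugate to $\sigma\chi$, which forces $\rho_i=\rho_{i+1}$.

\eqref{c2} \emph{The possible poles.} Let $\Lambda_t(f)=\int f(wu_+(x))\,dx$. The geometric lemma
gives an exact sequence
\[
0\to(\sigma_t)^w\to\rr I(t)\to\sigma_t\to0 .
\]
The surjection is evaluation at $1$. Its kernel comes from the functions supported in the open cell,
on which the integral has compact support and defines an isomorphism $\iota_t$ onto $(\sigma_t)^w$.
Let $\omega_t$ and $\omega'_t$ be the scalars by which $z=z_i$ acts on $\sigma_t$ and
$(\sigma_t)^w$. Since $z$ is even and $\rho_i=\rho_{i+1}$, they are $\omega_0\nu(z)^{\pm t/2}$.
If $\bar f$ is the image of $f$ in $\rr I(t)$, then
\begin{equation}\label{eq: pole}
(\omega'_t-\omega_t)\Lambda_t(f)=\iota_t\big((z-\omega_t)\bar f\big).
\end{equation}
For fixed $f|_K$ the right-hand side is entire, because the geometric lemma also applies to the
universal unramified twist of $\sigma$. So the only possible real pole is a simple one at $0$.
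The residue of $\Lambda_t$ kills the kernel of evaluation. It is therefore $f\mapsto\Theta f(1)$ for
some $\Theta\in\Hom_M(\sigma,\sigma^w)$.

\emph{The residue is not zero.} For $x\in\GL_a(D)$, lifted to the $i$-th block, the element
$\gamma(x)=(wxw^{-1})^{-1}x$ does not depend on the lift. From $u_+(x)=xu_+(1)x^{-1}$ and
\eqref{eq: w} we get, as in \cite[Lemma 6.8]{KLZ},
\[
wu_+(x)=u_+(-x^{-1})\,\gamma(x^{-1})\,u_-(x^{-1}).
\]
Take $f$ supported in the opposite big cell, with $f(u_-(x))=v$ for $x\in\Mat_a(\mathfrak o)$ and
$f(u_-(x))=0$ otherwise. Then
\[
\langle\Lambda_t(f),v^\vee\rangle=
\int_{\GL_a(D)\cap\Mat_a(\mathfrak o)}\nu(x)^t\varphi(\gamma(x))\,d^\times x,
\qquad\varphi(m)=\langle\sigma(m)v,v^\vee\rangle .
\]
The function $\varphi\circ\gamma$ is invariant under $z$ and compactly supported modulo $z^\Z$.
Summing a geometric series, we obtain
\begin{equation}\label{eq: res}
\lim_{t\to0}(1-\nu(z)^t)\langle\Lambda_t(f),v^\vee\rangle
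=\int_{z^\Z\backslash\GL_a(D)}\varphi(\gamma(x))\,d^\times x .
\end{equation}
The restriction $\sigma|_{M^0}$ contains an irreducible tensor product whose factors $i$ and $i+1$
are a representation $\rho^0$ and its transport by $w$. Take a pure tensor of unit vectors in it,
with the same vector $v_0$ in these two places. Let $\varphi_0$ be the diagonal matrix coefficient
of this tensor on $M^0$, extended by zero to $M$. Then
$\varphi_0(\gamma(x))=\abs{\langle\rho^0(x)v_0,v_0\rangle}^2$ for even $x$, and it is zero for odd
$x$. So the integral of $\varphi_0\circ\gamma$ is positive. On the other hand, $\varphi_0$ is a sum
of coefficients of the twists of $\sigma$ by the characters of $M/M^0$, and these twists are
$\sigma$ or $\sigma\eps$ by Lemma \ref{lem: classes}. Since $\eps\circ\gamma=1$, the integral
\eqref{eq: res} is nonzero for some coefficient of $\sigma$. Thus $\Theta\ne0$, which proves the
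claims on $\sigma^w$ and on the residue.

By \eqref{eq: pole}, $z$ does not act on $\rr I(0)$ by a scalar. Hence $\End I(0)=\C$, and the
unitary representation $I(0)$ is irreducible. (This step is due to Savin; see \cite[\S6.4]{KLZ}.)

\emph{The function $j$.} For real $t\ne0$ we have $\rr I(t)=\sigma_t\oplus\sigma_{-t}$, so
$\End I(t)=\C$. Hence $j$ is a scalar function. It has a double pole at $0$, and it is even by
admissibility. Up to a constant, $j$ is the composite of the integrals over the two opposite
unipotent radicals, so it can be computed in the merged block. The restriction of $\sigma$ to
$M_iM_{i+1}$ is a multiple of the unique irreducible representation with classes $(\rho,\rho)$.
Hence $j$ depends only on $\rho$, up to a constant.

Let $s>0$. If $j(s)\ne0$, then $I(s)\simeq I(-s)$. An irreducible subrepresentation then has both
$\sigma_s$ and $\sigma_{-s}$ in its Jacquet module, so $I(s)$ is irreducible.
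Suppose that $j$ vanishes at $s$ to order $m\ge1$, and work over $\C[t]/(t-s)^m$.
The Jacquet modules of $I(\pm t)$ still split as $\sigma_t\oplus\sigma_{-t}$. As $\iota_t$ is
bijective, $J(t)$ is bijective on the summand $\sigma_{-t}$, and $J(-t)$ is bijective on $\sigma_t$.
Their composite is zero, so $J(-t)$ kills $\sigma_{-t}$. The image $E$ of $J(-t)$ thus has Jacquet
module $\sigma_t$, which is indecomposable of length $m$. But $E$ has a unitary central character
and is square-integrable by Casselman's criterion, so it is semisimple. Hence $m=1$, and $E$ is a
subrepresentation of $I(s)$ with $\rr E=\sigma_s$.

If $j$ had no positive zero, $I(t)$ would be unitarizable for all $t>0$ by
Lemma \ref{lem: unit}\eqref{u2}. For large $t$ the summand $\sigma_{-t}$ of $\rr I(t)$ would violate
Lemma \ref{lem: unit}\eqref{u3}.

For uniqueness we follow \cite[Lemma A.3]{LM16}. Let $s$ and $s'$ be positive zeros. In $G_{3a}$
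consider $\Pi=\ii(\sigma'\nu_1^{x_1}\nu_2^{x_2}\nu_3^{x_3})$, where $\sigma'$ has classes
$(\rho,\rho,\rho)$, $x_1-x_2=s$, $x_2-x_3=s'$ and $x_1+x_2+x_3=0$. Its Jacquet module is
multiplicity free, so $\pi=\soc\Pi$ is irreducible. It lies in both subrepresentations of $\Pi$
induced from the twists of $E$ attached to $s$ and $s'$. By the geometric lemma, $x_1$ comes before
$x_2$, and $x_2$ before $x_3$, in every exponent of $\pi$. So $\pi$ is square-integrable, hence
Hermitian. This gives $\{x_1,x_2,x_3\}=\{-x_1,-x_2,-x_3\}$, that is, $s=s'$.
\end{proof}

\begin{corollary}\label{cor: stab}
A permutation of the blocks that normalizes $M$ fixes $\sigma$ if and only if it fixes the tuple
$(\rho_1,\dots,\rho_k)$.
\end{corollary}

\begin{proof}
Necessity is clear. After conjugation we may assume that equal classes are consecutive. The
stabilizer of the tuple is then generated by adjacent transpositions.
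\end{proof}

\section{Parabolic induction and graded Hecke algebras}\label{sec: hecke}

Keep $M$, $\sigma$ and $\rho_1,\dots,\rho_k$. For $x\in\R^k$ put
$\sigma[x]=\sigma\prod_i\nu_i^{s_{\rho_i}x_i}$. Let $S=\C[u_1,\dots,u_k]$. If $N$ is a module over
the completion of $S$ at a finite subset of $\R^k$, let $\sigma[N]$ be the space $\sigma\otimes N$
with the action $\sigma\otimes\prod_i\nu_i^{s_{\rho_i}u_i}$. For $H\supset M$, let $\Cat_H(\sigma)$
be the category of representations of $H$ of finite length whose irreducible subquotients have
cuspidal support of the form $(M,\sigma[x])$, $x\in\R^k$.

\begin{lemma}\label{lem: cusp}
The functor $N\mapsto\sigma[N]$ is an equivalence from the finite-dimensional $S$-modules supported
in $\R^k$ to $\Cat_M(\sigma)$.
\end{lemma}

\begin{proof}
Let $\tau\in\Cat_M(\sigma)$. The quotient of $\tau(z_i)$ by the scalar $\sigma(z_i)$ has positive
eigenvalues. So it equals $\nu(z_i)^{s_{\rho_i}u_i}$ for a unique operator $u_i$ with real
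eigenvalues that is a polynomial in $\tau(z_i)$. The representation
$\tau\prod\nu_i^{-s_{\rho_i}u_i}$ has a central character and all its constituents are $\sigma$.
It is therefore a multiple of $\sigma$, and its multiplicity space gives the inverse functor.
\end{proof}

We say that $\sigma$ is \emph{sorted for $H$} if equal classes $\rho_i$ are consecutive inside each
block of $H$. In that case let $W_H$ be generated by the transpositions $\varsigma_i=(i,i+1)$ such
that $\rho_i=\rho_{i+1}$ and $M_i$, $M_{i+1}$ lie in one block of $H$. Let $H'$ be the Levi subgroup
of the linear group $\GL_k(F)$ with Weyl group $W_H$, and let $\mathbf 1$ be the trivial character of
the diagonal torus.

\begin{theorem}\label{thm: equiv}
For the Levi subgroups $H\supset M$ for which $\sigma$ is sorted, there are equivalences
\[
\FF_H:\Cat_H(\sigma)\to\Cat_{H'}(\mathbf 1)
\]
that commute with parabolic induction and satisfy
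$\FF_M(\sigma[x])=\abs\cdot^{x_1}\otimes\dots\otimes\abs\cdot^{x_k}$.
If all the $\rho_i$ are equal, they also commute with the Jacquet functors.
\end{theorem}

\begin{proof}
Put $W=W_H$ and $t_i=u_i-u_{i+1}$. Let $\Hk=\Hk_H$ be the subalgebra of $\C(u)\rtimes W$ generated
by $S$ and the elements
\[
T_i=(1+t_i^{-1})\varsigma_i-t_i^{-1},\qquad\varsigma_i\in W .
\]
This is the graded Hecke algebra \cite{Lu}: the $T_i$ satisfy the Coxeter relations, the resulting
elements $T_w$ form a basis over $S$, and $S^W$ is central. We will identify $\Cat_H(\sigma)$ with
the finite-dimensional right $\Hk$-modules supported in $\R^k$.

\emph{Step 1: an action of $\Hk$.} Let $\Omega\subset\R^k$ be a $W$-orbit, $\mathfrak a$ its maximal
ideal in $S^W$, and $B$ the completion of $S$ at $\Omega$. Let $\mathcal K$ be the total ring of
fractions of $B$. Realize all the representations $\ii(\sigma[u])$ of $H$ on one space $\mathcal I$
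of functions on $K\cap H$. Then $\ii(\sigma[B])=\mathcal I\otimes B$.

For $\varsigma_i\in W$, inducing the operator of Proposition \ref{prop: corank} gives a map
$\ii(\sigma[\varsigma_iu])\to\ii(\sigma[u])$. As an operator on $\mathcal I$ it depends only on
$t=t_i$, and we denote it by $J_i(t)$. The function $j(s_{\rho_i}t)/(1-t^{-2})$ is even, analytic
and nowhere zero on $\R$, so it has an even analytic square root. Dividing $J_i$ by this root, with
the appropriate sign, we arrange that
\[
J_i(t)J_i(-t)=1-t^{-2}\qquad\text{and}\qquad J_i(t)-t^{-1}\ \text{is analytic on $\R$.}
\]
Then $N_i(t)=t(t+1)^{-1}J_i(t)$ satisfies $N_i(t)N_i(-t)=1$ and $N_i(0)=1$.

Let $W$ act on $\mathcal I\otimes\mathcal K$ through $\mathcal K$. The involutions
$N_i(t_i)\varsigma_i$ commute with $H$, and we claim that they satisfy the braid relations.
By multiplicativity, each side of such a relation consists of the same element of $W$, the same
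intertwining integral, an isomorphism between $\sigma$ and its conjugate that does not depend on $u$,
and normalizing factors. The factors on the two sides agree up to a constant, because $j$ depends
only on the class up to a constant. So the two sides have a constant ratio, and it is $1$ because
$N_i(0)=1$.

Hence $\mathcal K\rtimes W$ acts, with $\varsigma_i$ acting by $N_i(t_i)\varsigma_i$. The element
$T_i$ acts by
\[
J_i(t_i)\varsigma_i-t_i^{-1}=\big(J_i(t_i)-t_i^{-1}\big)\varsigma_i+t_i^{-1}(\varsigma_i-1),
\]
which preserves $\mathcal I\otimes B$. Put $S_n=S/\mathfrak a^nS$. We conclude that
$\Hk_{\Omega,n}=\Hk/\mathfrak a^n\Hk$ acts by $H$-endomorphisms on
$I_{\Omega,n}=\ii(\sigma[S_n])$.

\emph{Step 2: for $m\ge n$, the resulting map
$\Hk_{\Omega,n}\to\Hom_H(I_{\Omega,m},I_{\Omega,n})$ is bijective.}
The target is $\Hom_M(\rr I_{\Omega,m},\sigma[S_n])$, and $\rr I_{\Omega,m}$ is filtered by the
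conjugates of $\sigma[S_m]$. By Corollary \ref{cor: stab} only the conjugates under $W$ contribute,
and each of them is isomorphic to $\sigma[S_m]$. By Lemma \ref{lem: cusp} the target has dimension at
most $\abs W\dim S_n=\dim\Hk_{\Omega,n}$. So it is enough to prove injectivity.

Let $\mathbf J_w$ be the product of the operators $J_i(t_i)\varsigma_i$ along a reduced word for $w$.
Up to a unit of $B$ and an automorphism of the space of $\sigma$, the map
$f\mapsto(\mathbf J_wf)(1)$ on $\mathcal I$ is the intertwining integral over a Bruhat cell $C_w$.
Also, $T_w-\mathbf J_w$ is a $\mathcal K$-linear combination of the $\mathbf J_v$ with
$\dim C_v<\dim C_w$. Represent a nonzero element of $\Hk_{\Omega,n}$ as $T=\sum_vb_vT_v$, where each
$b_v\in S$ is either zero or outside $\mathfrak a^nS$. Choose $w$ with $b_w\ne0$ and $\dim C_w$
maximal. Take $f\in\mathcal I$ supported in the orbit, in the flag variety, of a permutation matrix
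of $C_w$ under a small congruence subgroup, and fixed by that subgroup. The support then misses the
closures of the other cells of dimension at most $\dim C_w$. For $f\ne0$ it follows that
$(Tf)(1)=e\otimes b_wb$, with $e$ a nonzero vector of $\sigma$ and $b\in B^\times$. This is not zero
in $\sigma[S_n]$.

\emph{Step 3: the equivalence.} For $\pi\in\Cat_H(\sigma)$ define a right $\Hk$-module
\[
\Psi_H(\pi)=\bigoplus_\Omega\varinjlim_n\Hom_H(I_{\Omega,n},\pi).
\]
The Jacquet module of $\pi$ along the lower triangular parabolic subgroup with Levi factor $M$ is
cuspidal. Its largest subrepresentation in $\Cat_M(\sigma)$ is thus a direct summand, which is exact
in $\pi$. By the second adjunction and Lemma \ref{lem: cusp}, this summand is $\sigma[\Psi_H(\pi)]$.
So $\Psi_H$ is exact, and its values are finite-dimensional and supported in $\R^k$.

An irreducible $\pi$ is a quotient of the representation induced from some $\sigma[x]$ along some
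parabolic subgroup with Levi factor $M$, that is, for some ordering of the blocks. By
Proposition \ref{prop: corank}\eqref{c1} we may exchange adjacent blocks with different classes
$\rho_i$. Hence $\pi$ is a quotient of $\ii(\sigma[wx])$ for some $w\in W$, and $\Psi_H(\pi)\ne0$.
By exactness, every object is a quotient of a finite sum of the $I_{\Omega,n}$.

Step 2 gives $\Psi_H(I_{\Omega,n})=\Hk_{\Omega,n}$, since different orbits give different cuspidal
supports. Moreover $\Hom_H(I_{\Omega,n},\pi)=\Hom_\Hk(\Hk_{\Omega,n},\Psi_H(\pi))$, as both sides are
the part of $\Psi_H(\pi)$ killed by $\mathfrak a^n$. Every object on either side has a presentation by
finite sums of the $I_{\Omega,n}$ or of the $\Hk_{\Omega,n}$. Hence $\Psi_H$ is an equivalence.

\emph{Step 4: conclusion.} Let $M\subset H_1\subset H$. For $\varsigma_i\in W_{H_1}$, the operator
$T_i$ for $H$ is induced from the one for $H_1$. So the right adjoint of
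$\ii:\Cat_{H_1}(\sigma)\to\Cat_H(\sigma)$ corresponds to restriction from $\Hk_H$ to $\Hk_{H_1}$, and
$\ii$ corresponds to $-\otimes_{\Hk_{H_1}}\Hk_H$.

All of this applies in particular to $H'$ and $\mathbf 1$, where the reducibility point is $1$ and the
algebra is the same. Put $\FF_H=\Psi_{H'}^{-1}\Psi_H$. If the $\rho_i$ are equal, then the Jacquet
functors preserve our categories by Corollary \ref{cor: stab}. They are the left adjoints of
induction, so they correspond as well.
\end{proof}

\section{Multisegments, standard modules and classification}

\subsection{The linear case}

For real $a\le b$ with $b-a\in\Z$ let $[a,b]=\{\abs\cdot^a,\abs\cdot^{a+1},\dots,\abs\cdot^b\}$.
A finite formal sum of such segments is a \emph{real multisegment}. Recall that $[a,b]$
\emph{precedes} $[a',b']$ if $a'-a\in\Z$ and $a<a'\le b+1\le b'$, and that two segments are
\emph{linked} if one precedes the other. An enumeration $\Delta_1,\Delta_2,\dots$ is
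\emph{admissible} if no $\Delta_i$ precedes a later one.

We use the following results of \cite{Ze}; see also \cite{LM16}. The representation
$\abs\cdot^a\times\dots\times\abs\cdot^b$ has irreducible socle $Z([a,b])$ and cosocle $L([a,b])$.
For an admissible enumeration of $\m$ put
\[
\zeta(\m)=Z(\Delta_1)\times Z(\Delta_2)\times\cdots,\qquad
\lambda(\m)=L(\Delta_1)\times L(\Delta_2)\times\cdots.
\]
Then $Z(\m)=\soc\zeta(\m)$ and $L(\m)=\cos\lambda(\m)$ are irreducible and occur once. Each of $Z$ and
$L$ parametrizes the irreducible representations with cuspidal support in $\abs\cdot^\R$.
Reversing the order of the factors in these products interchanges socle and cosocle.
The other constituents of $\zeta(\m)$ and $\lambda(\m)$ are indexed by multisegments obtained from $\m$
by repeatedly replacing two linked segments by their union and intersection.
If the segments of $\m$ are pairwise unlinked, then $\zeta(\m)$ and $\lambda(\m)$ are irreducible, and
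$L(\m)=\soc\lambda(\n)$, where $\n$ is obtained by cutting $\m$ into singletons.

\subsection{Reduced towers}

For a unitary cuspidal class $\rho$ put $\nu_\rho=\nu^{s_\rho}$ and
\[
[a,b]_\rho=\{\rho\nu_\rho^a,\rho\nu_\rho^{a+1},\dots,\rho\nu_\rho^b\}.
\]
This set of classes is a \emph{segment}, and $s_\rho(a+b)/2$ is its \emph{midpoint}.
Segments on different $\rho$ are never linked. A \emph{multisegment} $\m$ is a finite formal sum of
segments. It amounts to a family of real multisegments $\m_\rho$, almost all zero.
Its \emph{degree} is the sum of the ranks of the members of its segments.

\begin{definition}
A \emph{marking} of a multisegment $\m$ of degree $r$ is a conjugacy class of cuspidal pairs of $G_r$
whose classes, counted with multiplicity, are the members of the segments of $\m$.
We write $\mm$ for $\m$ together with a marking.
\end{definition}

By Lemma \ref{lem: classes} and Corollary \ref{cor: stab} there are two markings, exchanged by $\eps$,
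if an odd number of these members are double. Otherwise there is one. Also, a marking contains
exactly one cuspidal representation for each ordering of the members.

Enumerate the segments of $\mm$ admissibly, and list the members of each in increasing order. This
determines a cuspidal representation $\sigma[x]$ in the marking. Let $H$ have one block for each
segment. By Theorem \ref{thm: equiv}, the representation $\ii(\sigma[x])$ of $H$ has irreducible socle
and cosocle. Inducing them to $G_r$ we obtain the \emph{standard modules} $\zeta(\mm)$ and
$\lambda(\mm)$.

\begin{theorem}\label{thm: reduced}
Suppose that the tower is reduced.
\begin{enumerate}
\item The standard modules do not depend on the admissible enumeration. The representations
$Z(\mm)=\soc\zeta(\mm)$ and $L(\mm)=\cos\lambda(\mm)$ are irreducible and occur in them once.
\item Both $Z$ and $L$ are bijections from the marked multisegments of degree $r$ to $\Irr G_r$.
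They commute with twisting by characters, with the contragredient and with complex conjugation.
\item If $\mm$ and $\nn$ have the same marking, then
\[
[\zeta(\mm):Z(\nn)]=\prod_\rho[\zeta(\m_\rho):Z(\n_\rho)],\qquad
[\lambda(\mm):L(\nn)]=\prod_\rho[\lambda(\m_\rho):L(\n_\rho)],
\]
and $Z(\mm)\simeq L(\nn)$ if and only if $Z(\m_\rho)\simeq L(\n_\rho)$ for all $\rho$.
\end{enumerate}
\end{theorem}

\begin{proof}
Two admissible enumerations differ by exchanges of adjacent unlinked segments. For such an exchange,
first induce to the Levi subgroup in which the two blocks are merged. By Theorem \ref{thm: equiv} the
result is irreducible for both orders, so the two results are isomorphic.

Now fix a marking, and an order on the classes $\rho$ that occur. For every multisegment with this
marking, use an enumeration in which the segments are grouped by $\rho$ in that order. The unitary
representation $\sigma$ is then the same for all of them, and it is sorted for $G_r$. The equivalence
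$\FF_{G_r}$ sends $\zeta(\mm)$ to $\bigotimes_\rho\zeta(\m_\rho)$ and $\lambda(\mm)$ to
$\bigotimes_\rho\lambda(\m_\rho)$. Everything except the last sentence of the second part now follows
from the linear case.

The number $s_\rho$ is a reducibility point, so it is unchanged by unitary twists, duality and
conjugation. Compatibility with twists and conjugation is then clear from the construction.
For duality, reverse the order of the members of each segment, and of the segments on each $\rho$.
By Theorem \ref{thm: equiv}, this exhibits $Z(\mm)$ as a quotient of a representation induced from a
cosocle. Dualizing gives $Z(\mm)^\vee\hookrightarrow\zeta(\mm^\vee)$. The case of $L$ is symmetric.
\end{proof}

Let $\pi=Z(\m)$ for a real multisegment $\m$. Place $\m$ on $\rho$, mark it, and denote the class of
the resulting representation by $\pi_\rho$.

\begin{corollary}\label{cor: blocks}
Suppose that all the classes of $\sigma$ equal $\rho$, and let $\tau\in\Cat_H(\sigma)$ be irreducible
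with $\FF_H(\tau)=\pi_1\otimes\dots\otimes\pi_m$. Then the classes of $\tau$ are the $(\pi_i)_\rho$.
\end{corollary}

\begin{proof}
If each $\pi_i$ is $Z$ of one segment, apply Lemma \ref{lem: frob} to
$\tau\hookrightarrow\ii(\sigma[x])$. In general write $\pi_i=Z(\m_i)$. Then $\tau$ embeds in
$\ii(\tau_0)$, where $\tau_0$ is of the kind just treated. By Lemmas \ref{lem: frob} and
\ref{lem: classes}, a member of the $i$-th class of $\tau$ embeds in $\zeta(\mm_i)$ for some marking
of $\m_i$ placed on $\rho$.
\end{proof}

\subsection{Arbitrary towers}\label{sec: general}

Now let the tower be arbitrary. Multisegments, and the representations defined above, refer to the
reduced tower $G^\flat$. The group $X$ acts on marked multisegments by twisting. Let $X_\mm$ be the
stabilizer of $\mm$.

Enumerate the segments of $\mm$ by decreasing midpoints, which is admissible. Let $H_\mm$ be the Levi
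subgroup with one block for each value of the midpoint. Inducing in stages, we write
\[
\zeta(\mm)=\ii(\tau^Z_\mm),\qquad\lambda(\mm)=\ii(\tau^L_\mm)
\]
with representations $\tau_\mm^Z$ and $\tau_\mm^L$ of $H_\mm^\flat$. Segments with equal midpoints are
unlinked. So, as in the proof of Theorem \ref{thm: reduced}, these two representations are irreducible
and do not depend on the enumeration. Let $\Xi^Z(\mm)$ and $\Xi^L(\mm)$ be the sets of isomorphism
classes of constituents of $\tau_\mm^Z\otimes\eta$ and $\tau_\mm^L\otimes\eta$.

\begin{theorem}\label{thm: main}
Let $G_r$ be any covering of $\GL_r(D)$, $r\ge2$.
\begin{enumerate}
\item For $\xi\in\Xi^Z(\mm)$ the representation $Z(\mm,\xi)=\soc\ii(\xi)$ is irreducible and occurs
once in $\ii(\xi)$. The $Z(\mm,\xi)$ are the constituents of $Z(\mm)\otimes\eta$.
\item Let $\mm$ run over representatives of the $X$-orbits of marked multisegments of degree $r$, and
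let $\xi$ run over $\Xi^Z(\mm)$. Then $(\mm,\xi)\mapsto Z(\mm,\xi)$ is a bijection onto $\Irr G_r$.
\item Let $\sigma[x]$ belong to the marking of $\mm$, with $\sigma$ unitary. Then the representation
$\ii(\sigma)$ of $G_r^\flat$ is irreducible and fixed by $X_\mm$. The set $\Xi^Z(\mm)$ is in bijection
with the simple modules of the twisted group algebra of $X_\mm$ with commutator $b_{\ii(\sigma)}$.
In particular, its size is the order of the radical of $b_{\ii(\sigma)}|_{X_\mm}$.
\end{enumerate}
The same statements hold for $L(\mm,\xi)=\cos\ii(\xi)$, $\xi\in\Xi^L(\mm)$, with $L(\mm)$ in place of
$Z(\mm)$.
\end{theorem}

\begin{proof}
Let $\tau=\tau_\mm^Z$. Characters in $X$ preserve midpoints, so $\tau^Z_{\mm\chi}=\tau\chi$ and
$X_\mm\subset X_\tau\subset X_{Z(\mm)}=X_\mm$. Write $\tau\otimes\eta=\bigoplus_\xi\xi\otimes U_\xi$,
where the $U_\xi$ are the simple modules of $\End(\tau\otimes\eta)$. By Proposition \ref{prop: eta},
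\[
Z(\mm)\otimes\eta=\bigoplus_\xi\soc\ii(\xi)\otimes U_\xi .
\]
The homomorphism $\End(\tau\otimes\eta)\to\End(Z(\mm)\otimes\eta)$ matches the bases of that
proposition up to nonzero scalars, so it is an isomorphism. Hence the representations $\soc\ii(\xi)$
are irreducible and pairwise inequivalent.

If $Z(\nn)$ occurs in $\zeta(\mm)/Z(\mm)$, then the sum of the squares of the lengths of the segments
is larger for $\nn$ than for $\mm$. So $\nn$ is not a twist of $\mm$, and $Z(\nn)\otimes\eta$ is
disjoint from $Z(\mm)\otimes\eta$. This proves the first part. The second follows from
Proposition \ref{prop: eta} and Theorem \ref{thm: reduced}. The same arguments apply to $L$.

For the third part it is enough to show that $b_\pi$ is the restriction of $b_{\ii(\sigma)}$ for every
irreducible $\pi$ with cuspidal support $\sigma[x]$. Write $\pi=L(\mm)$. Let $\mm_0$ be obtained by
translating each segment of $\mm$ to midpoint $0$, keeping $\sigma$. Then $\lambda(\mm_0)=L(\mm_0)$ is
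induced from a twist of $\tau_\mm^L$ by a positive character. By \eqref{eq: b}, the forms $b_{L(\mm)}$
and $b_{L(\mm_0)}$ agree on $X_\mm$. Cut $\mm_0$ into singletons to get $\nn$, so that
$X_\mm\subset X_\nn$. The socle of $\lambda(\nn)$ is $L(\mm_0)$ and its cosocle is $L(\nn)$. By
\eqref{eq: b}, $b_{L(\mm_0)}$ agrees on $X_\nn$ with $b_{L(\nn)}$, and hence with $b_{L(\nn_0)}$.
Finally $L(\nn_0)=\lambda(\nn_0)=\ii(\sigma)$.
\end{proof}

\begin{example}
The parameter $\xi$ cannot be absorbed into the cuspidal data. Suppose that $D=F$, that $G^\flat$ is
the trivial covering, and that $\chi\in X$ has order two. The unitary representation
$(1\otimes\chi)\otimes\eta$ of the covering torus of $G_2$ is irreducible. For $\mm=\{1\}+\{\chi\}$ we
have $X_\mm=\{1,\chi\}$, so the induced representation has two inequivalent constituents.
\end{example}

We now compare with \cite{KLZ}, whose notation $\zeta(\m)_\omega$, $Z(\m)_\omega$ we keep. There
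$\omega$ is a character of the center of $G_r$, and weak equivalence means equivalence up to the group
$X_n$ of characters of $F^\times/F^{\times n}$.

\begin{corollary}\label{cor: KP}
Let $(G_r)$ be an $n$-fold Kazhdan--Patterson tower. The weak equivalence classes of multisegments of
\cite{KLZ} are in natural bijection with the multisegments of $G^\flat$. The representation
$Z(\m)_\omega$ is a constituent of $Z(\mm)\otimes\eta$ for some marking of $\m$, and
\[
[\zeta(\m)_\omega:Z(\n)_\omega]=\prod_\rho[\zeta(\m_\rho):Z(\n_\rho)] .
\]
The same holds for $\lambda$ and $L$.
\end{corollary}

\begin{proof}
By \cite[Lemma 4.1]{KLZ} we have $\beta=(\cdot,\cdot)_n^{c'}$ for an odd integer $c'$, and the
commutator in $G_r$ of a scalar $y$ with $g$ is $(y,\det g)_n^{rc'-1}$. In $G_r^\flat$ this commutator
becomes $(y,\det g)_n^{-1}\eps(g)^{rp(y)}$. So $X_n$ fixes every class of $G_r^\flat$. As $X_n$
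contains $X$ and $\eps$, Proposition \ref{prop: eta} matches classes with weak equivalence classes.
Restriction to the blocks shows that a cuspidal metaplectic tensor product
$(\rho_1\otimes\dots\otimes\rho_k)_\omega$ lies in some $\sigma[x]\otimes\eta$ with the matching
classes. Since $I(s_\rho)$ is not semisimple, neither is $I(s_\rho)\otimes\eta$. Hence $s_\rho$ is the
reducibility point of \cite[Proposition 6.10]{KLZ}, and the two notions of segment agree.

Weakly equivalent representations of a Levi subgroup on which the center of $G_r$ acts by the same
$\omega$ are isomorphic \cite[Remark 4.4]{KLZ}. So the $\omega$-part of $\sigma[x]\otimes\eta$ is $e$
copies of $(\rho_1\otimes\dots\otimes\rho_k)_\omega$, where $e>0$ depends only on $\omega$ and the
marking. Taking induced representations and socles, we see that the $\omega$-parts of
$\zeta(\mm)\otimes\eta$ and $Z(\nn)\otimes\eta$ are $e$ copies of $\zeta(\m)_\omega$ and of
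$Z(\n)_\omega$. Now apply Theorem \ref{thm: reduced}. For $L$ use cosocles.
\end{proof}

\section{Unitarizable representations and reducibility points}

\subsection{The unitary dual}

Write $\m^{(x)}$ for the translate of a real multisegment by $x\in\R$. For integers $l,h\ge1$ and
$0<\alpha<\frac12$ put
\[
\Delta_l=[\tfrac{1-l}2,\tfrac{l-1}2],\qquad
\uu(l,h)=\sum_{i=1}^h\Delta_l^{(i-(h+1)/2)},\qquad
\uu(l,h;\alpha)=\uu(l,h)^{(\alpha)}+\uu(l,h)^{(-\alpha)} .
\]
A real multisegment is \emph{of unitary type} if it is a sum of multisegments $\uu(l,h)$ and
$\uu(l,h;\alpha)$.

\begin{theorem}\label{thm: unitary}
Let $G_r$ be any covering of $\GL_r(D)$, $r\ge2$. Then $L(\mm,\xi)$ is unitarizable if and only if
every $\m_\rho$ is of unitary type. The same criterion holds for $Z(\mm,\xi)$, and for the
representations $L(\m)_\omega$ and $Z(\m)_\omega$ of the Kazhdan--Patterson coverings.
\end{theorem}

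We use three facts about the linear groups $\GL_k(F)$.
\begin{enumerate}
\item[(a)] Each of $L(\m)$ and $Z(\m)$ is unitarizable if and only if $\m$ is of unitary type, and a
product of irreducible unitarizable representations is irreducible \cite{Ta,Be}.
\item[(b)] $L(\m+\n)$ is a subquotient of $L(\m)\times L(\n)$ (see \cite{LM16}).
\item[(c)] If $\pi\times\pi$ and $\pi'$ are irreducible, then $\soc(\pi'\times\pi)$ is irreducible
(\cite[\S2]{LM18}, after \cite{KKKO}).
\end{enumerate}
It is also part of Tadi\'c's theorem that
$L(\uu(l,h;\alpha))=L(\uu(l,h)^{(\alpha)})\times L(\uu(l,h)^{(-\alpha)})$.

\begin{proof}
By Proposition \ref{prop: eta} and Corollary \ref{cor: KP} we may assume that the tower is reduced.
Take $\sigma$ sorted for $G_r$, and let $H$ have one block for each $\rho$. Then $H'=G_r'$, so
$\ii:\Cat_H(\sigma)\to\Cat_{G_r}(\sigma)$ is an equivalence. It commutes with Hermitian duals.
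By Lemma \ref{lem: unit}\eqref{u1}, an irreducible $\ii(\tau)$ is unitarizable if and only if $\tau$
is. The classes of $\tau$ are the representations attached to the individual $\m_\rho$, by the proof
of Corollary \ref{cor: blocks}. In view of Lemma \ref{lem: classes} and (a), it remains to prove for
a fixed $\rho$ that
\[
\text{$\pi$ is unitarizable}\iff\text{$\pi_\rho$ is unitarizable.}
\]
Call $\pi$ \emph{good} if $\pi_\rho$ is unitarizable. By Theorem \ref{thm: equiv} and
Corollary \ref{cor: blocks}, a product $\pi\times\pi'$ corresponds to $\ii(\tau)$, where $\tau$ has
classes $(\pi_\rho,\pi'_\rho)$. Here $\tau$ is the only irreducible object of its category
$\Cat_H(\sigma)$ with these classes. By Theorem \ref{thm: reduced}, $\tau$ is therefore Hermitian if
$\pi$ and $\pi'$ are.

\emph{Unitarizable representations are good.} Put $U_h=L(\uu(l,h))$, and let $U_0$ be the
representation of the trivial group. Casselman's criterion shows that $(U_1)_\rho$ is
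square-integrable, since Jacquet modules correspond. Suppose that $U_h$ is good. By
Lemma \ref{lem: classes} there is only one $\tau$ with classes $((U_h)_\rho,(U_h)_\rho)$, so
$\tau^w\simeq\tau$. For $t=2\alpha s_\rho$ the representation $\ii(\tau_t)$ corresponds to
$U_h\abs\det^\alpha\times U_h\abs\det^{-\alpha}$, which is irreducible for $0\le\alpha<\frac12$.
By Lemma \ref{lem: unit}\eqref{u2} the representations $L(\uu(l,h;\alpha))$ are good, and so are all
subquotients at $\alpha=\frac12$. Now
\[
\uu(l,h)^{(1/2)}+\uu(l,h)^{(-1/2)}=\uu(l,h+1)+\uu(l,h-1).
\]
By (a) and (b), the irreducible representation $U_{h+1}\times U_{h-1}$ is one of these subquotients.
By Lemma \ref{lem: unit}\eqref{u1}, $U_{h+1}$ is good. Thus all $L(\uu(l,h))$ and
$L(\uu(l,h;\alpha))$ are good, and so are their products.

\emph{Good representations are unitarizable.} Let $L(\m)$ be good. Then $L(\m)_\rho$ is Hermitian, so
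$\m$ is a sum of segments $\Delta_l$ and pairs $\mathfrak p_l(x)=\Delta_l^{(x)}+\Delta_l^{(-x)}$ with
$x>0$. Write $x=\frac{h-1}2+\alpha$ with $0\le\alpha<\frac12$. The multisegment $\uu(l,h)$ if
$\alpha=0$, or $\uu(l,h;\alpha)$ if $\alpha>0$, is the sum of $\mathfrak p_l(x)$ and of terms
$\Delta_l$ and $\mathfrak p_l(y)$ with $0<y<\frac{h-1}2$. By induction on $h$, $\mathfrak p_l(x)$ is a
difference of multisegments of unitary type. So there is $\n$ such that $\n$ and $\m+\n$ are both of
unitary type.

The product $L(\m)\times L(\n)$ corresponds to a unitarizable representation, so it is semisimple.
Its socle is irreducible by (a) and (c). By (b) it equals $L(\m+\n)$, which is unitarizable.
Lemma \ref{lem: unit}\eqref{u1}, applied to the linear group, shows that $L(\m)$ is unitarizable.
\end{proof}

\subsection{The reducibility point}

Fix a nontrivial character $\psi$ of $D$. A representation is \emph{generic} if it has nonzero
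coinvariants for the character $u\mapsto\psi(\sum u_{i,i+1})$ of the upper unitriangular group.
This property is unaffected by twists and by passing to a constituent of $\pi\otimes\eta$. So we may
again assume that the tower is reduced. For tame Kazhdan--Patterson and Savin coverings, the generic
representations were classified in \cite{GWZ}.

\begin{theorem}\label{thm: srho}
For every unitary cuspidal class $\rho$, the number $1/s_\rho$ is a positive integer, and
$Z(\Delta_l)_\rho$ is generic if and only if $l\le1/s_\rho$.
\end{theorem}

\begin{proof}
Let $P_m\subset G_m$ be the inverse image of the matrices with last row $(0,\dots,0,1)$. Then
$P_m=G_{m-1}\ltimes V$ with $V=D^{m-1}$. View $\psi$ as a character of the last coordinate of $V$.
For a representation $\tau$ of $P_m$ put $\Phi\tau=\nu^{-1/2}\tau_{V,\psi}$, a representation of
$P_{m-1}$. The group $G_{m-1}$ is transitive on the nontrivial characters of $V$. Hence $V$ acts
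trivially on $\tau$ if $\Phi\tau=0$.

We claim that $\Phi$ preserves unitarizability. For a compact open set $O$ of characters of $V$, let
$e_O$ be the corresponding orthogonal projection on $\tau$. For $v\in\tau$ the measure
$O\mapsto\|e_Ov\|^2$ is invariant under a compact open subgroup of $G_{m-1}$, under which the orbit of
$\psi$ is open. So $\|e_Ov\|^2/\operatorname{vol}(O)$ is the same for all small neighborhoods $O$ of
$\psi$. It vanishes exactly when $v$ maps to zero in $\tau_{V,\psi}$, and $g\in P_{m-1}$ multiplies it
by $\nu(g)$. This proves the claim.

Let $\rho$ have rank $a$, and let $\pi_l$ be a member of $Z(\Delta_l)_\rho$. It is a representation of
$G_r$, $r=la$, and it is unitarizable by Theorem \ref{thm: unitary}. It is generic if and only if
$\Phi^{r-1}\pi_l\ne0$. For $1\le h<r$ let $\pi_l^{[h]}=(\Phi^{h-1}\pi_l)_V$, a representation of
$G_{r-h}$. It is obtained from the normalized Jacquet module of type $(r-h,h)$ by taking Whittaker
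coinvariants in the second block and twisting by $\nu^{1/2}$. That Jacquet module is zero unless
$h=ma$. In that case, by Theorem \ref{thm: equiv} and Corollary \ref{cor: blocks}, it is irreducible
with classes
\[
\big(\pi_{l-m}\nu_\rho^{-m/2},\ \pi_m\nu_\rho^{(l-m)/2}\big).
\]
Thus $\pi_l^{[h]}\ne0$ if and only if $h=ma$ with $\pi_m$ generic. The element $z_1\in G_{r-h}$ then
acts on $\pi_l^{[h]}$ by a scalar of absolute value $\nu(z_1)^{(1-ms_\rho)/2}$.

If $\pi_m$ is generic, take $l=m+1$. Lemma \ref{lem: unit}\eqref{u3} gives $ms_\rho\le1$.
If $\pi_l$ is not generic, let $h<r$ be maximal with $\Phi^{h-1}\pi_l\ne0$. Then $V$ acts trivially on
this representation, so $\pi_l^{[h]}$ is nonzero and unitarizable. Hence $ms_\rho=1$ for an integer
$m<l$. By the first implication, $\pi_l$ is not generic for large $l$, so the second shows that
$1/s_\rho$ is an integer. The two implications together give the criterion.
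\end{proof}

\end{document}
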